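\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Infinity harmonic functions on contact manifolds]{Regularity of infinity harmonic functions on contact sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that infinity harmonic functions on the Heisenberg groups, and on all contact sub-Riemannian manifolds, have H\"older continuous horizontal derivatives. The main step is a gain of regularity in the vertical direction, which reduces the problem to the Euclidean $C^{1,\alpha}$ estimate (the theorem of Evans and Savin for manifolds of dimension three, and its recent extension for higher dimensions). The contact assumption cannot be omitted: on the Engel group there are infinity harmonic functions which are not differentiable.
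\end{abstract}

\maketitle

\section{Introduction}

In the 1960's Aronsson \cite{A} began the study of functions whose Lipschitz constant on every subdomain is as small as their boundary values allow. They are now called infinity harmonic because, by a theorem of Jensen \cite{J}, in $\R^k$ they are the viscosity solutions of $\langle D^2u\,Du,Du\rangle=0$. An account of the theory can be found in \cite{ACJ}. This equation is elliptic in one direction only, and its regularity theory has developed slowly. In the plane, Savin \cite{S} showed that solutions are $C^1$, and Evans and Savin \cite{ESa} obtained a $C^{1,\alpha}$ estimate. Evans and Smart \cite{ESm} proved everywhere differentiability in all dimensions. The $C^{1,\alpha}$ estimate for $k\geq3$ is the main result of the recent preprint \cite{O}.

On a sub-Riemannian manifold the corresponding equation is
$$
\Delta_\infty u:=\tfrac12\langle\nabla_Hu,\nabla_H|\nabla_Hu|^2\rangle=0,
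$$
where $\nabla_H$ is the horizontal gradient. Bieske \cite{B} proved existence and uniqueness of solutions on the Heisenberg group. The theory was extended to Carnot groups, where the metric and the viscosity definitions agree, in \cite{BC,W,DMV}. Solutions are locally Lipschitz for the sub-Riemannian distance (see \cite{FFM} for the inhomogeneous equation), so their horizontal gradient exists almost everywhere. For the $p$-Laplacian on the Heisenberg groups, with $p$ finite, the horizontal gradient is H\"older continuous \cite{MZ,CCZ}, but the estimates depend on $p$.

For $p=\infty$, as far as we know, it has remained open whether the horizontal gradient is continuous, or even exists at every point, already on the first Heisenberg group.

In this paper we solve this problem on every contact sub-Riemannian manifold. We show (Theorem \ref{main}) that if $u$ is infinity harmonic on $\Omega$ and $X$ is a smooth horizontal vector field, then $Xu$ exists everywhere and
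$$
|Xu(p)-Xu(q)|\leq C\,(\osc_\Omega u)\,d(p,q)^\alpha
$$
on compact subsets of $\Omega$, with $\alpha>0$ depending only on the dimension $2n+1$. The last step of the proof uses the Euclidean estimate in $\R^{2n}$. Thus for $n=1$ we rely on \cite{ESa}, and for $n\geq2$ on the preprint \cite{O}. No other step depends on either of them.

\medskip

We now outline the argument. Write the points of the Heisenberg group as $(z,t)\in\R^{2n}\times\R$. A Lipschitz function is only $1/2$-H\"older continuous in $t$, and this bound is invariant under dilations. If we could improve the exponent, then $u$ would be almost independent of $t$ on small balls, and the Euclidean theory could be applied. So we have to compare the values of $u$ at two points on the same vertical line.

We do so by a two-point comparison, as in the Riemannian doubling of variables of Azagra, Ferrera and Sanz \cite{AFS}. They compare second order information at two different points by means of parallel transport. The defect of this transport, that is the second variation of the distance along parallel directions, is bounded in terms of the curvature, and comparison follows because the strictness of the equation dominates the defect. Our argument has a similar shape, with a different transport and a different source of strictness.

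Section 2 deals with the strictness. Since our equation involves only the distance, we can replace second order jets by the finite differences of Armstrong and Smart \cite{AS1}. We obtain a maximum principle for $v(y)-w(y')$ which allows a defect $\delta$ at a scale $\eps$, at the price of an error of order $(\delta\rho^2/\eps^2)^{1/3}$. Here $\rho$ is the inradius of the domain, so thin domains are favorable.

Section 3 deals with the transport. Vertical translations have no defect, but they move the boundary points of a domain as far as the interior ones, so they give no interior estimate. We use instead a flow $\phi_s$ which preserves the contact structure and is very close to a screw motion. It leaves invariant the thin ellipsoid
$$
t^2+|z|^2/\rho^2<1.
$$
It moves the center vertically, by a distance of order $s^{1/2}$, but it moves the boundary \emph{horizontally}, by a distance of order $s/\rho$. Its defect is of order $s\rho^2\eps$. In Section 4 we choose $\rho=s^{3/8}$ and $\eps=s^{5/8}$, which makes all the errors of order $s^{5/8}$. This is the improvement we were looking for.

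In Section 5 we apply the same maximum principle again, to approximate $u$ on small balls by Euclidean infinity harmonic functions, and we deduce the main theorem and a Liouville theorem. Section 6 contains examples. One of them shows that differentiability fails on the Engel group, so that the main theorem does not extend to all Carnot groups.

\medskip

We will use the following notation. The closed ball of center $x$ and radius $r$ is $B(x,r)$, and for a function $v$ we write
$$
v^r(x)=\sup_{B(x,r)}v,\qquad v_r(x)=\inf_{B(x,r)}v.
$$
For a set $D$ we put $D_r=\{x:d(x,D)\leq r\}$. Sub-Riemannian manifolds are assumed to be smooth, connected and complete, and our reference for them is \cite{ABB}. The letter $C$ denotes constants which may change from line to line and never depend on the solution.

\section{A two-point maximum principle in length spaces}

In this section $(M,d)$ is a length space whose closed balls are compact. Any two points are then joined by a minimizing geodesic, so $(v^r)^{r'}=v^{r+r'}$.

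\begin{defn}
A continuous function $u$ on an open set $\Omega\subset M$ is \emph{infinity harmonic} if $\Lip(u,\overline U)=\Lip(u,\partial U)$ for every open set $U\Subset\Omega$ with nonempty boundary.
\end{defn}

We need two known facts. First, a Lipschitz function on a nonempty closed set $Y\subset M$ has an extension to $M$, with the same Lipschitz constant, which is infinity harmonic on $M\setminus Y$ \cite{Ju,PSSW}. Second, $u$ is infinity harmonic if and only if both $u$ and $-u$ satisfy comparison with cones \cite{CEG,CDP,PSSW}. This means that, whenever $U\Subset\Omega$ is open, $x\notin U$ and $a\geq0$, an inequality $u\leq b+a\,d(x,\cdot)$ which holds on $\partial U$ also holds on $U$. Taking a punctured ball for $U$, we get
\begin{equation}\label{cone}
u(y)\leq u(x)+\frac{d(x,y)}{R}\bigl(u^R(x)-u(x)\bigr)\qquad\text{for }y\in B(x,R)\subset\Omega,
\end{equation}
and the same for $-u$. It follows that $u$ is locally Lipschitz, with a constant controlled by its oscillation, and that
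\begin{equation}\label{convex}
2u^r(x)\leq u^{2r}(x)+u(x),\qquad 2u_r(x)\geq u_{2r}(x)+u(x)
\end{equation}
whenever $B(x,2r)\subset\Omega$.

\begin{rem}\label{viscosity}
Our regularity proofs only use that $u$ and $-u$ satisfy \eqref{cone}. They therefore apply to continuous viscosity solutions of $\Delta_\infty u=0$ on any contact sub-Riemannian manifold. Indeed, if \eqref{cone} failed, then $u-\omega(d(x,\cdot))$ would have a local maximum at some $y\neq x$, for a smooth $\omega$ with $\omega'>0>\omega''$. Take $x'\neq y$ close to $y$ on a minimizing geodesic from $x$ to $y$. Since there are no nonconstant abnormal minimizers, $\varrho=d(x,x')+d(x',\cdot)$ is smooth near $y$, with $|\nabla_H\varrho|=1$ (see \cite{ABB}). It touches $d(x,\cdot)$ from above at $y$, and $\Delta_\infty\omega(\varrho)=(\omega')^2\omega''<0$, a contradiction.
\end{rem}

The next result lets one of the two functions satisfy \eqref{convex} only approximately. Its proof combines the finite differences of \cite{AS1} with the patching of regions of small slope from \cite{CGW,PSSW,AS2}, and estimates of this kind appear in \cite{BCR}. We give the details because we need the dependence on $\rho$.

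\begin{prop}\label{twopoint}
Let $0<\eps\leq\rho$ and $\delta,m>0$. Let $D\subset M$ be a bounded open set, each of whose points is at distance at most $\rho$ from $M\setminus D$. Let $v,w$ be continuous functions on $D_{2\eps}$, with oscillation at most $m$, such that
$$
2v^\eps\leq v^{2\eps}+v+\delta,\qquad 2w_\eps\geq w_{2\eps}+w\qquad\text{on }D.
$$
Then
$$
\sup_D(v-w)\leq\sup_{\partial D}(v^{2\eps}-w_{2\eps})+10\left(\frac{m^2\delta\rho^2}{\eps^2}\right)^{1/3}.
$$
\end{prop}

\begin{proof}
We may assume that $m=1$ and $0\leq w\leq1$. Put $E=5(\delta\rho^2/\eps^2)^{1/3}$. If $E\geq1$ the statement is trivial, so suppose that $E<1$, and set
$$
\eta=\frac{E\eps}{4\rho},\qquad K=\frac E4,\qquad\text{so that}\quad K\eta^2=\frac{125}{64}\delta>\delta.
$$
Consider the continuous functions $V=v^\eps$ and $W=w_\eps$ on $D_\eps$. Thus $V(x)-W(x)$ is the maximum of $v(y)-w(y')$ over all pairs $y,y'\in B(x,\eps)$. Write $S^+f=f^\eps-f$ and $S^-f=f-f_\eps$. On $D$ we have $V^\eps=v^{2\eps}$ and $V_\eps\geq v$, and symmetrically for $W$. Hence the hypotheses give
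\begin{equation}\label{discrete}
S^-V\leq S^+V+\delta,\qquad S^+W\leq S^-W\qquad\text{on }D.
\end{equation}

We first modify $W$ on the set $F=\{x\in D:S^-W(x)<\eta\}$. By \eqref{discrete},
\begin{equation}\label{small}
|W(y)-W(x)|<\eta\qquad\text{if }x\in F,\ d(x,y)\leq\eps.
\end{equation}
For $x\in D_\eps$ define $\widehat W(x)=\inf\{W(x_k)+k\eta\}$. The infimum is taken over all chains $x=x_0,\dots,x_k$, $k\geq0$, such that $d(x_i,x_{i+1})\leq\eps$, the points $x_0,\dots,x_{k-1}$ belong to $F$, and $x_k\notin F$. Then $\widehat W=W$ outside $F$, and $\widehat W\geq W$ by \eqref{small}. By following a geodesic towards $M\setminus D$ we find a chain with $k\leq2\rho/\eps$. Using \eqref{small} again we obtain
$$
W\leq\widehat W\leq W+4\eta\rho/\eps=W+E.
$$
We claim that
\begin{equation}\label{patched}
S^-\widehat W\geq\max\{\eta,S^+\widehat W\}\qquad\text{on }D.
\end{equation}
Let $x\in D$ and $y\in B(x,\eps)$. If $y\in F$, we can put $y$ in front of any chain starting at $x$, so $\widehat W(y)\leq\widehat W(x)+\eta$. If $y\notin F$, then $\widehat W(y)=W(y)\leq\widehat W(x)+S^+W(x)$. Therefore
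$$
S^+\widehat W(x)\leq\max\{\eta,S^-W(x)\}.
$$
If $x\in F$, the definition gives $\widehat W(x)=\eta+\widehat W_\eps(x)$, that is $S^-\widehat W(x)=\eta$. If $x\notin F$, let $y$ minimize $W$ on $B(x,\eps)$. Then $W(x)-W(y)\geq\eta$, so $y\notin F$ by \eqref{small}, and $S^-\widehat W(x)\geq S^-W(x)\geq\eta$. In both cases \eqref{patched} follows.

Next we make the inequality strict. The function $f(a)=a-Ka^2$ is increasing on $[0,2]$, and $\widetilde W=f(\widehat W)$ satisfies $|\widetilde W-W|\leq E$. By \eqref{patched}, on $D$ we have
$$
S^-\widetilde W-S^+\widetilde W=f'(\widehat W)(S^-\widehat W-S^+\widehat W)+K(S^-\widehat W)^2+K(S^+\widehat W)^2\geq K\eta^2.
$$
Suppose that, at some $x\in D$, the function $V-\widetilde W$ is within $\theta$ of its supremum over $D_\eps$. At this point $S^+V\leq S^+\widetilde W+\theta$ and $S^-V\geq S^-\widetilde W-\theta$, so \eqref{discrete} gives $K\eta^2-2\theta\leq\delta$. This is false for small $\theta$. Hence the supremum can be computed on $D_\eps\setminus D$, and
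$$
\sup_D(v-w)\leq\sup_D(V-W)\leq\sup_{D_\eps\setminus D}(V-W)+2E.
$$
Every point of $D_\eps\setminus D$ is within distance $\eps$ of $\partial D$, and the result follows.
\end{proof}

\section{A contact flow with small defect}

For an invertible skew-symmetric $2n\times2n$ matrix $J$, let $\HH_J$ be $\R^{2n}\times\R$ with the product
$$
(z,t)\cdot(z',t')=\bigl(z+z',\,t+t'+\tfrac12\langle Jz,z'\rangle\bigr).
$$
A curve is horizontal if it is annihilated by the left-invariant contact form
$$
\vartheta=dt-\tfrac12\langle Jz,dz\rangle.
$$
A smooth family of positive definite matrices $g_x$ defines norms $|\xi|_x=\langle g_x\xi,\xi\rangle^{1/2}$. The length of a horizontal curve is then $\int|\dot z|_x$, and $d$ is the resulting distance. The Heisenberg group $\HH^n$ corresponds to the standard complex structure $J_0$ and to $g_x=I$.

On small balls every contact manifold is close to one of these groups with $g_x=I$. To make this precise, fix $\Lambda\geq1$ and put $Q=\{|z|\leq2,\ |t|\leq2\Lambda\}$.

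\begin{defn}
Let $0\leq\kappa\leq1/4$. We call $(J,g,u)$ a \emph{$\kappa$-configuration} if
\begin{enumerate}
\item $\|J\|\leq\Lambda$ and $\|J^{-1}\|\leq\Lambda$;
\item $(1-\kappa)|\xi|\leq|\xi|_x\leq(1+\kappa)|\xi|$ for all $x\in\HH_J$ and $\xi\in\R^{2n}$;
\item $u$ is $1$-Lipschitz on $(\HH_J,d)$, vanishes at $0$, and satisfies \eqref{convex} for all $x\in Q$ and $r\leq1/2$.
\end{enumerate}
In statements about configurations, all constants depend only on $n$ and $\Lambda$.
\end{defn}

Let $u$ be a bounded, nonconstant, infinity harmonic function on an open subset $\Omega$ of a contact sub-Riemannian manifold, and let $p_0\in\Omega$. By Darboux's theorem we can identify a neighborhood of $p_0$ with an open subset of $\HH_{J_0}$, endowed with some metric $g$.

\begin{lem}\label{rescale}
There are a neighborhood $U$ of $p_0$ and constants $\Lambda,C_1,r_0$, independent of $u$, with the following property. Let $L=C_1\osc_\Omega u$, $p\in U$, $A=g_p^{-1/2}$ and $0<r\leq r_0$. Then there is a $C_1r$-configuration $(J,\tilde g,\tilde u)$ such that
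$$
\tilde u(z,t)=\frac{u\bigl(p\cdot(rAz,r^2t)\bigr)-u(p)}{Lr}\qquad\text{on }Q.
$$
If the manifold is $\HH^n$, it can be taken to be a $0$-configuration.
\end{lem}

\begin{proof}
Put $J=AJ_0A$, and choose $\Lambda$ so that condition (1) holds for all $p$ near $p_0$. The map $\Phi(z,t)=p\cdot(rAz,r^2t)$ is an isomorphism from $\HH_J$ onto $\HH_{J_0}$ followed by a left translation, so it preserves horizontal curves. It multiplies lengths by $r$ if we give $\HH_J$ the norms $|A\xi|_{\Phi(x)}$. On $Q'=\{|z|\leq5,\ |t|\leq10\Lambda\}$ these norms lie between $(1-Cr)|\xi|$ and $(1+Cr)|\xi|$. We extend them to $\HH_J$ with bounds of the same form, and this defines $\tilde g$. In the case of $\HH^n$ we take $\tilde g=I$.

A horizontal curve of length at most $1$ which starts in $Q$ stays in the interior of $Q'$. Hence $\Phi$ maps $B(x,\ell)$ onto $B(\Phi(x),r\ell)$ for $x\in Q$ and $\ell\leq1$. So $\tilde u$, defined on $Q'$ by the formula in the statement, satisfies \eqref{convex} on $Q$. Near $p_0$ the distance $d$ is comparable to that of $\HH^n$. By \eqref{cone}, $\tilde u$ is therefore $1$-Lipschitz on $Q'$ if $C_1$ is large, and we take any $1$-Lipschitz extension of it.
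\end{proof}

We now define the transport. Flows of contact vector fields were used by Kor\'anyi and Reimann \cite{KR} to construct quasiconformal maps, and ours is an explicit flow of this type. For $\rho>0$ put
$$
H(z,t)=1-t^2-\frac{|z|^2}{\rho^2},\qquad D=\{H>0\}.
$$
For $|t|\leq2$ and small $s$, define
$$
\psi_s(t)=\frac{t+\tanh s}{1+t\tanh s},\qquad
\phi_s(z,t)=\Bigl(\sqrt{\psi_s'(t)}\;O_sz,\ \psi_s(t)\Bigr),
$$
where $O_s=\exp(-2s\rho^{-2}J^{-1})$. The matrix $O_s$ is orthogonal and commutes with $J$. Since $\psi_s$ is the flow of $(1-t^2)\partial_t$, we have $\partial_s\log\psi_s'=-2\psi_s$. Thus $\phi_s$ is the flow of
$$
Z(z,t)=\bigl(-2\rho^{-2}J^{-1}z-tz,\ 1-t^2\bigr).
$$
Part (2) of the following result is loosely analogous to the curvature estimate in \cite[Section 3]{AFS}.

\begin{prop}\label{transport}
There is $c>0$ such that, for every $\kappa$-configuration $(J,g,u)$ and all $0<\eps\leq\rho\leq c$ and $|s|\leq c$, the function $v=u\circ\phi_s$ satisfies:
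\begin{enumerate}
\item $v^{2\eps}-u_{2\eps}\leq C(|s|/\rho+\eps)$ on $\partial D$;
\item $2v^\eps\leq v^{2\eps}+v+C(|s|\rho^2+\kappa)\eps$ on $D$.
\end{enumerate}
Moreover, every point of $D$ is at distance at most $2\rho$ from $\HH_J\setminus D$.
\end{prop}

\begin{proof}
Since $\langle Jz,z\rangle=0$, the lines $\tau\mapsto(\tau z,t)$ are horizontal. This proves the last assertion. Using also $1-\psi_s^2=(1-t^2)\psi_s'$ and $\langle Jz,J^{-1}z\rangle=-|z|^2$, we find
\begin{equation}\label{identities}
\phi_s^*\vartheta=\psi_s'\,\vartheta,\qquad H\circ\phi_s=\psi_s'\,H,\qquad\vartheta(Z)=H.
\end{equation}
So $\phi_s$ preserves horizontal curves, it leaves $D$ and $\partial D$ invariant, and its orbits on $\partial D$ are horizontal. These orbits have speed at most $C/\rho$, whence
\begin{equation}\label{boundary}
d(x,\phi_s(x))\leq C|s|/\rho\qquad\text{for }x\in\partial D.
\end{equation}

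Let $x=(z_0,t_0)\in\overline D$, $y=\phi_s(x)$ and $\lambda=\sqrt{\psi_s'(t_0)}$. We have $|\psi_s'-1|+|\psi_s''|\leq C|s|$, so $2/3\leq\lambda\leq3/2$ if $c$ is small. Consider a horizontal curve of length at most $3\eps$ starting at $x$. Along it,
$$
|z|\leq5\rho,\qquad|\dot t|\leq C\rho|\dot z|,\qquad|t-t_0|\leq C\rho^2.
$$
The $z$-component of the velocity of its image under $\phi_s$ is
$$
O_s\left(\sqrt{\psi_s'(t)}\,\dot z+\frac{\psi_s''(t)}{2\sqrt{\psi_s'(t)}}\,\dot t\,z\right),
$$
whose Euclidean norm is at most $\lambda(1+C|s|\rho^2)|\dot z|$. Hence the length of the curve is multiplied by at most $\lambda(1+\nu)$, where $\nu=C(|s|\rho^2+\kappa)$. The same argument applies to $\phi_{-s}$ at the point $y$, with $1/\lambda$ in place of $\lambda$. For $r\leq2\eps$ we conclude that
\begin{equation}\label{balls}
B\Bigl(y,\frac{\lambda r}{1+\nu}\Bigr)\subset\phi_s\bigl(B(x,r)\bigr)\subset B\bigl(y,\lambda(1+\nu)r\bigr).
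\end{equation}

As $u$ is $1$-Lipschitz, \eqref{boundary} and \eqref{balls} imply (1). From \eqref{balls} we also get
$$
v^\eps(x)\leq u^{\lambda\eps}(y)+\lambda\nu\eps,\qquad v^{2\eps}(x)\geq u^{2\lambda\eps}(y)-2\lambda\nu\eps.
$$
Now (2) follows from \eqref{convex}, applied at $y\in Q$ with $r=\lambda\eps$.
\end{proof}

\section{Regularity in the vertical direction}

It remains to balance the displacement of the boundary against the defect.

\begin{prop}\label{gain}
There is $\sigma_0>0$ such that every $\kappa$-configuration satisfies
$$
|u(0,\sigma)|\leq C|\sigma|^{5/8}\qquad\text{whenever }\ \kappa^{4/7}\leq|\sigma|\leq\sigma_0.
$$
\end{prop}

\begin{proof}
Let $\sigma\neq0$ and write $\sigma=\tanh s$, so that $|\sigma|\leq|s|\leq2|\sigma|$. Take
$$
\rho=|s|^{3/8},\qquad\eps=|s|^{5/8}.
$$
Then $|s|/\rho=\eps$ and $\kappa\leq|s|^{7/4}=|s|\rho^2$. By Proposition \ref{transport} we can apply Proposition \ref{twopoint} to $v=u\circ\phi_s$ and $w=u$, with $2\rho$ in place of $\rho$, with $m=C$, and with $\delta=C|s|\rho^2\eps$. Evaluating at $0\in D$ we obtain
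$$
u(0,\sigma)=v(0)-u(0)\leq C\eps+C\left(\frac{|s|\rho^4}{\eps}\right)^{1/3}\leq C|s|^{5/8}.
$$
The same applies to $-u$.
\end{proof}

\begin{thm}\label{vertical}
Let $u$ be a bounded infinity harmonic function on an open subset $\Omega$ of a contact sub-Riemannian manifold, and take Darboux coordinates $(z,t)$ around $p_0\in\Omega$. There are a neighborhood $U$ of $p_0$ and constants $C,\tau_0>0$, independent of $u$, such that
$$
|u(z,t+\tau)-u(z,t)|\leq C\,(\osc_\Omega u)\,|\tau|^{19/36}
$$
for $(z,t)\in U$ and $|\tau|\leq\tau_0$. On $\HH^n$, in the standard coordinates, this holds with the exponent $5/8$.
\end{thm}

\begin{proof}
Apply Lemma \ref{rescale} at $p=(z,t)$. By Proposition \ref{gain},
$$
|u(z,t+r^2\sigma)-u(z,t)|\leq CLr|\sigma|^{5/8}
$$
provided that $r\leq r_0$, $|\sigma|\leq\sigma_0$ and $C_1r\leq|\sigma|^{7/4}$. Choose $r=|\sigma|^{7/4}/C_1$. Then $\tau=r^2\sigma$ satisfies $|\tau|=C_1^{-2}|\sigma|^{9/2}$, and the right-hand side is at most $CL|\sigma|^{19/8}\leq CL|\tau|^{19/36}$. On $\HH^n$ we have $\kappa=0$, so we can take $r=r_0$ instead.
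\end{proof}

We have not tried to optimize these exponents. What matters is that they are larger than $1/2$.

\section{Regularity of the horizontal gradient}

We first show that a solution which hardly depends on $t$ is close to a Euclidean solution.

\begin{prop}\label{approx}
Let $(J,g,u)$ be a $\kappa$-configuration, and let $0<\mu\leq4^{-5}$. Assume that $\kappa\leq\mu$ and $|u(z,t)-u(z,0)|\leq\mu$ on $Q$. Then there is a $2$-Lipschitz function $h$ on $\R^{2n}$, infinity harmonic on the open Euclidean unit ball, such that
$$
|u(z,t)-h(z)|\leq C\mu^{1/5}\qquad\text{for }(z,t)\in Q,\ |z|\leq1.
$$
\end{prop}

\begin{proof}
Let $|z|,|z'|\leq2$. The horizontal lift of the segment $[z,z']$ joins $(z,0)$ to $(z',\frac12\langle Jz,z'\rangle)\in Q$. Hence $|u(z,0)-u(z',0)|\leq2|z-z'|+\mu$. It follows that the $2$-Lipschitz function
$$
v(z)=\min_{|z'|\leq2}\bigl\{u(z',0)+2|z-z'|\bigr\}
$$
satisfies $|u(z,t)-v(z)|\leq2\mu$ on $Q$.

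If $|z|\leq1$ and $\ell\leq1/2$, the ball $B((z,0),\ell)$ is contained in $Q$. Its projection onto $\R^{2n}$ lies between the Euclidean balls of center $z$ and radii $\ell/(1+\kappa)$ and $\ell/(1-\kappa)$. Therefore $|u^\ell(z,0)-v^\ell(z)|\leq C\mu$, where $v^\ell$ is computed with Euclidean balls. Setting $\eps=\mu^{1/5}\leq1/4$, we deduce from \eqref{convex} that
$$
2v^\eps\leq v^{2\eps}+v+C\mu\qquad\text{for }|z|\leq1.
$$

Let $h$ be a $2$-Lipschitz function which equals $v$ for $|z|\geq1$ and is infinity harmonic for $|z|<1$. Outside $D=\{|z|<1-3\eps\}$ we have $|v-h|\leq12\eps$, so $v^{2\eps}-h_{2\eps}\leq20\eps$ on $\partial D$. Proposition \ref{twopoint}, applied in $\R^{2n}$ with $\rho=1$, gives
$$
v-h\leq20\eps+C(\mu/\eps^2)^{1/3}\leq C\mu^{1/5}\qquad\text{on }D.
$$
The opposite inequality is obtained in the same way from $-u$, $-v$ and $-h$.
\end{proof}

Here is the Euclidean estimate that we will use. It is due to Evans and Savin \cite{ESa} for $k=2$, and it is the main theorem of \cite{O} for $k\geq3$.

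\begin{thm}\label{euclid}
For each $k\geq2$ there are $\alpha_0\in(0,1)$ and $C$ with the following property. Every bounded infinity harmonic function $h$ on the open unit ball of $\R^k$ is of class $C^1$, and for $|z|,|z'|<1/2$ it satisfies
$$
|Dh(z)|\leq C\osc h,\qquad|Dh(z)-Dh(z')|\leq C\,(\osc h)\,|z-z'|^{\alpha_0}.
$$
\end{thm}

We can now prove our main result.

\begin{thm}\label{main}
Let $M$ be a contact sub-Riemannian manifold of dimension $2n+1$. Let $\alpha_0$ be the exponent of Theorem \ref{euclid} for $k=2n$, and put
$$
\alpha=\frac{\alpha_0}{91+90\alpha_0}.
$$
Let $\Omega\subset M$ be open, $K\subset\Omega$ compact, and $X$ a smooth horizontal vector field. Then every bounded infinity harmonic function $u$ on $\Omega$ has a derivative $Xu$ at each point, and for all $p,q\in K$,
$$
|Xu(p)|\leq C\osc_\Omega u,\qquad|Xu(p)-Xu(q)|\leq C\,(\osc_\Omega u)\,d(p,q)^\alpha.
$$
The constant $C$ depends only on $M$, $\Omega$, $K$ and $X$.
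\end{thm}

\begin{proof}
By compactness it is enough to work in Darboux coordinates on a small neighborhood $U'\Subset U$ of a point $p_0$, where $U$ is as in Lemma \ref{rescale} and Theorem \ref{vertical}. Denote by $z(x)$ the first component of a point $x$.

Let $p\in U'$, let $r$ be small, and consider the function $\tilde u$ of Lemma \ref{rescale}. By Theorem \ref{vertical},
$$
|\tilde u(z,t)-\tilde u(z,0)|\leq Cr^{-1}(r^2)^{19/36}=Cr^{1/18}\qquad\text{on }Q.
$$
So Proposition \ref{approx} applies with $\mu=Cr^{1/18}$, and provides a function $h$ with $|\tilde u-h|\leq Cr^{1/90}$. Since $\tilde u(0)=0$, Theorem \ref{euclid} yields
\begin{equation}\label{flat}
|\tilde u(z,t)-\langle Dh(0),z\rangle|\leq C\bigl(r^{1/90}+|z|^{1+\alpha_0}\bigr)\qquad\text{for }|z|<\tfrac12,\ |t|\leq1.
\end{equation}

Given a small $\ell>0$, define $\theta$ by $\ell=\theta^{91+90\alpha_0}$, and choose $r=\ell/\theta$. Then $r^{1/90}=\theta^{1+\alpha_0}$ and $\theta^{\alpha_0}=\ell^\alpha$. The points of $B(p,\ell)$ have the form $p\cdot(rAz,r^2t)$ with $|z|\leq C\theta$ and $|t|\leq C\theta^2$. Hence, by \eqref{flat}, the vector $a(p,\ell)=LA^{-1}Dh(0)$ satisfies $|a(p,\ell)|\leq CL$ and
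$$
|u(x)-u(p)-\langle a(p,\ell),z(x)-z(p)\rangle|\leq CLr\theta^{1+\alpha_0}=CL\ell^{1+\alpha}
$$
for $x\in B(p,\ell)$.

The projection of $B(p,\ell)$ contains the Euclidean ball of center $z(p)$ and radius $\ell/C$. It follows that $|a(p,\ell)-a(p,\ell')|\leq CL\ell^\alpha$ for $\ell/2\leq\ell'\leq\ell$. Summing a geometric series, we see that $a(p,\ell)$ has a limit $a(p)$ as $\ell\to0$, and that $|a(p,\ell)-a(p)|\leq CL\ell^\alpha$. Thus $|a(p)|\leq CL$ and, for $d(x,p)$ less than a fixed constant,
\begin{equation}\label{taylor}
|u(x)-u(p)-\langle a(p),z(x)-z(p)\rangle|\leq CL\,d(x,p)^{1+\alpha}.
\end{equation}

Now let $p,q\in U'$ be close to each other, and subtract the two expansions \eqref{taylor} on $B(q,d(p,q))$. We get an affine function of $z$, with gradient $a(p)-a(q)$, which is bounded by $CL\,d(p,q)^{1+\alpha}$ on a Euclidean ball of radius $d(p,q)/C$. Therefore $|a(p)-a(q)|\leq CL\,d(p,q)^\alpha$.

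Finally, if $\xi$ is the $z$-component of $X$, then \eqref{taylor} shows that $Xu(p)$ exists and equals $\langle a(p),\xi(p)\rangle$. This proves both estimates.
\end{proof}

On the Heisenberg groups, \eqref{taylor} says in particular that $u$ is Pansu differentiable at every point. Translations and dilations give the following.

\begin{cor}\label{liouville}
If $u$ is infinity harmonic on a neighborhood of $B(x,R)\subset\HH^n$, then for $p,q\in B(x,R/2)$,
$$
|\nabla_Hu(p)-\nabla_Hu(q)|\leq C(n)\left(\frac{d(p,q)}R\right)^{\alpha}\frac{\osc_{B(x,R)}u}{R}.
$$
Consequently, an infinity harmonic function on $\HH^n$ such that $|u|\leq C(1+d(0,\cdot))$ has the form $u(z,t)=\langle a,z\rangle+b$.
\end{cor}

\begin{proof}
The estimate is Theorem \ref{main} for the unit ball, rescaled. Letting $R\to\infty$, we find that the vector $a(p)$ in \eqref{taylor} is a constant $a$. Then $u-\langle a,z\rangle$ is constant along horizontal curves, hence constant.
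\end{proof}

\section{Examples}

\begin{ex}
If $h$ is infinity harmonic on $\R^{2n}$, then $u(z,t)=h(z)$ is a viscosity solution on $\HH^n$. This is seen by restricting a test function at $p$ to the plane $\{p\cdot(\xi,0):\xi\in\R^{2n}\}$. Aronsson's function $|z_1|^{4/3}-|z_2|^{4/3}$ thus shows that Theorem \ref{main} cannot hold with an exponent larger than $1/3$.
\end{ex}

\begin{ex}[The Grushin plane]
Consider $\R^2$ with the distance defined by the fields $\partial_x$ and $x\partial_y$. The map $\pi(z_1,z_2,t)=(z_1,t+z_1z_2/2)$ sends the standard horizontal frame of $\HH^1$ to these fields, so it maps each ball onto a ball of the same radius. If $u$ is infinity harmonic on an open subset of the Grushin plane, then $\pm u\circ\pi$ satisfy \eqref{cone}. By Remark \ref{viscosity} and Theorem \ref{main}, the derivatives of $u$ along the two fields exist and are locally H\"older continuous.
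\end{ex}

Our last example shows that neither Theorem \ref{main} nor Corollary \ref{liouville} extends to all Carnot groups. It exploits the rigidity of the abnormal lines of the Engel group. The same phenomenon is behind the nondifferentiability of the distance found in \cite{LPS}.

\begin{ex}[The Engel group]
Realize the Engel group as $\R^4$ with the orthonormal horizontal frame
$$
X_1=\partial_x+y\,\partial_w+y^2\partial_z,\qquad X_2=\partial_y.
$$
On $\Sigma=\{y=0\}$ put $f=x-(z_+)^{1/3}$. We claim that \emph{there is a $1$-Lipschitz function $u$, infinity harmonic on the whole group, which equals $f$ on $\Sigma$.}

Let us check first that $f$ is $1$-Lipschitz. Take a unit speed horizontal curve of length $\ell$ from $q_0\in\Sigma$ to $q_1\in\Sigma$, and set
$$
e=\int_0^\ell(1-\dot x)=\ell-(x_1-x_0),\qquad I=\int_0^\ell y^2.
$$
We have $\dot y^2=1-\dot x^2\leq2(1-\dot x)$, and $y$ vanishes at both ends. Hence
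$$
\max y^2\leq\int_0^\ell|y\dot y|\leq\sqrt{2eI}.
$$
Since $\dot z=y^2\dot x$, it follows that
$$
z_0-z_1=\int_0^\ell y^2(1-\dot x)-I\leq e\sqrt{2eI}-I\leq\frac{e^3}2.
$$
Therefore
$$
f(q_1)-f(q_0)\leq x_1-x_0+\bigl((z_0-z_1)_+\bigr)^{1/3}\leq x_1-x_0+e=\ell.
$$

Now let $Y_j=\{q\in\Sigma:d(0,q)\geq j\}$. Let $u_j$ be a $1$-Lipschitz extension of $f|_{Y_j}$ which is infinity harmonic outside $Y_j$. Each line $x\mapsto(x,0,w,z)$ is a unit speed horizontal curve, both of its ends lie in $Y_j$, and $f$ grows along it with slope exactly $1$. This forces $u_j=f$ on all of $\Sigma$. A subsequence of $(u_j)$ converges locally uniformly, and comparison with cones passes to the limit. This proves the claim.

The dilations $(x,y,w,z)\mapsto(\lambda x,\lambda y,\lambda^2w,\lambda^3z)$ multiply distances by $\lambda$. So for $q=(0,0,0,z)$, $z>0$, we have
$$
u(q)-u(0)=-z^{1/3}=-c\,d(0,q)
$$
with a constant $c>0$. No expansion $u(q)=u(0)+ax+by+o(d(0,q))$ is then possible. Thus $u$ is not Pansu differentiable at the origin, and in particular it does not have a continuous horizontal gradient.

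If the coordinate $w$ is omitted, the same proof works on $\R^3$ with the Martinet frame $\partial_x+y^2\partial_z$, $\partial_y$. This structure is contact exactly where $y\neq0$, so the contact assumption cannot be dropped even in dimension three.
\end{ex}

\end{document}
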